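\documentclass[a4paper,10pt]{article}

\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\newtheorem{defi}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{theo}{Theorem}
\newtheorem{rmq}{Remark}
\newtheorem{rmqs}[rmq]{Remarks}
\newenvironment{dem}{\par\noindent{\bf Proof }}{\hspace*{\fill}$\Box$\par\medskip}

\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Ee}{{\mathcal E}}
\newcommand{\Zz}{{\mathcal Z}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\fe}{{\mathfrak e}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\dist}{\mathrm{dist}}
\DeclareMathOperator{\rank}{rank}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{\bf Sharp Spectral Multipliers for Sub-Laplacians\\ on Compact Lie Groups and Homogeneous Spaces}
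\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small{\bf Abstract}: The sharp multiplier theorem of Cowling and Sikora for $SU(2)$ is extended to every compact semisimple Lie group and to every left-invariant metric on the orthogonal complement of a Cartan subalgebra. The order of smoothness required is half the topological dimension, measured in $L^2$ Sobolev norms, and it is optimal. The theorem holds more generally on compact homogeneous spaces whose Levi forms have rank at least twice the corank of the distribution. The proof uses no formula for eigenvalues or eigenfunctions.}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We consider functions $F(\sqrt L)$ of a sub-Laplacian
\begin{equation}\label{eq:L}
L=-(X_1^2+\cdots+X_n^2),
\end{equation}
where the $X_i$ are bracket-generating left-invariant vector fields on a compact connected Lie group $G$ of dimension $d$. The regularity of $F:[0,\infty)\to\C$ is measured by the Mihlin--H\"ormander norm
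\begin{equation}\label{eq:MH}
\|F\|_{(s)}:=|F(0)|+\sup_{t>0}\|\eta\,F(t\,\cdot)\|_{H^s(\R)},
\end{equation}
with a fixed non-zero $\eta\in C_c^\infty((0,\infty))$. The problem is to find the smallest order above which this norm controls $F(\sqrt L)$ on all the spaces $L^p$, $1<p<\infty$.

For elliptic operators the answer is $d/2$ (see \cite{SeSo}). In general the order is at least $d/2$ \cite{MMN}, while the theorems based on heat kernel bounds \cite{Al,DOS} ask for more than $Q/2$ derivatives, in an $L^\infty$ Sobolev norm. Here $Q$ is the Hausdorff dimension for the Carnot--Carath\'eodory distance, and $Q>d$ as soon as $L$ is not elliptic. In 2001, Cowling and Sikora \cite{CS} closed this gap for the standard sub-Laplacian of $SU(2)$, for which $d=3$ and $Q=4$. To our knowledge it has remained open on every compact simple group of rank at least two.

The natural generalization of their setting is the following:
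\begin{itemize}
\item $G$ is any compact connected \emph{semisimple} Lie group, of dimension $d$ and rank $\ell$,
\item $\ft$ is the Lie algebra of a maximal torus and $\ft^\perp$ is its orthogonal complement for the Killing form,
\item $X_1,\ldots,X_n$ is an \emph{arbitrary} basis of $\ft^\perp$, so that $Q=d+\ell$.
\end{itemize}
For the corresponding operator \eqref{eq:L} we prove two statements.

\medskip

\textbf{Theorem A }{\it Let $s>d/2$. For every $F\in H^s(\R)$ supported in $[1/3,3/4]$,
\begin{equation*}
\sup_{\lambda\geq1}\|F(\sqrt L/\lambda)\|_{L^1\to L^1}\leq C_s\|F\|_{H^s}.
\end{equation*}
}

\textbf{Theorem B }{\it If $\|F\|_{(s)}<\infty$ for some $s>d/2$, then $F(\sqrt L)$ is of weak type $(1,1)$ and bounded on $L^p(G)$ for $1<p<\infty$, with norms at most a constant times $\|F\|_{(s)}$. The number $d/2$ cannot be replaced by a smaller one.}

\medskip

Both are special cases of results on homogeneous spaces $G/H$, Theorems~\ref{theo:L1} and~\ref{theo:main} below. These assume a lower bound on the rank of the Levi forms (Definition~\ref{def:rank}) and nothing on the invariant metric. Besides the case above, the assumption is satisfied by
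\begin{itemize}
\item every invariant bracket-generating distribution of corank one,
\item every invariant distribution of corank at most $\ell/2$, if $G$ is simple,
\item an open dense set of left-invariant distributions of any given corank $k\leq(d-\ell)/5$ on a semisimple group,
\item real and complex Stiefel manifolds of large enough dimension, fibred over their Grassmannians.
\end{itemize}
We do not determine the critical order for \emph{all} invariant sub-Laplacians. In particular, nothing is proved in step three or more.

Most of the literature concerns stratified nilpotent groups. There the order $Q/2$ is due to Christ \cite{Ch} and to Mauceri and Meda \cite{MaMe}. It was lowered to $d/2$ on Heisenberg and related groups by M\"uller and Stein \cite{MuSt} and by Hebisch \cite{He}, and Martini and M\"uller \cite{MM} showed that $Q/2$ is never optimal in step two. A sharp theorem on the Engel group is given in \cite{HY}. The recent preprint \cite{Two} exhibits a two-step group on which the critical order exceeds $d/2$ and varies with the metric, so that some hypothesis on the brackets is to be expected. On the compact side, the method of \cite{CS} has been carried over to complex and quaternionic spheres \cite{CKS,CCMS,ACMM}. These proofs rest on the explicit decomposition into spherical harmonics, which is not available for a general metric.

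Our argument replaces explicit formulae by two estimates. The first one says where the convolution kernel lives. A kernel with spectrum in $\{\sqrt L\leq\lambda\}$ has derivatives of size $\lambda$ along the left-invariant fields $X_i$ and also along their right-invariant counterparts. Away from a set of large codimension, these two families span the tangent space. The part of the kernel which oscillates much faster than $\lambda$ must therefore concentrate near that set. On nilpotent groups, the idea of producing weights from left- and right-invariant fields is due to Hebisch and Zienkiewicz \cite{HZ} and was developed by Martini \cite{Ma}. Here the Casimir operators take the place of their central derivatives. The second estimate counts the joint eigenvalues of $L$ and the Casimir operators in thin windows, by a multiplier identity in the manner of Morawetz \cite{Mo}. The count deteriorates when the Casimir eigenvalues are large, and the rank condition is what allows the first estimate to pay for this loss. The two are put together by finite speed of propagation, as in \cite{CS}.

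\subsection*{Organisation of the paper and notation}

Section~\ref{s:setting} defines the operators, the rank condition and the kernels. The concentration estimate is proved in Section~\ref{s:weights} and the eigenvalue count in Section~\ref{s:count}. They are combined into an $L^1$ bound in Section~\ref{s:L1}, from which the main result follows in Section~\ref{s:main}. Appendix~\ref{a:facts} states the classical results that we use, and Appendix~\ref{a:rank} verifies the rank condition in the examples.

The Lie algebra $\fg$ carries a fixed $\Ad(G)$-invariant scalar product. An element $X\in\fg$ is identified with a left-invariant vector field, and $\tilde X$ denotes the right-invariant one:
\begin{equation*}
Xu(g)=\frac{d}{dt}u(g\exp tX)\Big|_{t=0},\qquad
\tilde Xu(g)=\frac{d}{dt}u((\exp tX)g)\Big|_{t=0}.
\end{equation*}
At the point $g$, the fields $\tilde X$ and $\Ad(g^{-1})X$ coincide. The Haar measure has total mass one, $\|\cdot\|$ is the norm of $L^2(G)$, and $u^*(g)=\overline{u(g^{-1})}$, so that $\tilde Xu^*=-(Xu)^*$. We write $A\lesssim B$ for $A\leq CB$. The constant may depend on $G$, $H$, $L$ and on orders of differentiation, but never on frequencies, radii or multipliers.

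%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Invariant Sub-Laplacians and their Kernels \label{s:setting}}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $G$ be a compact connected Lie group, $H$ a closed subgroup with Lie algebra $\fh$, and $M=G/H$, with base point $o$. From here on, $d=\dim M$. Functions on $M$ are regarded as right-$H$-invariant functions on $G$. For Theorems A and B one takes $H=\{e\}$.

\begin{defi}[Invariant sub-Laplacian]
Let $\fd\subsetneq\fh^\perp$ be an $\Ad(H)$-invariant subspace. Endow it with any $\Ad(H)$-invariant scalar product, and let $X_1,\ldots,X_n$ be an orthonormal basis for that product. The associated {\bf invariant sub-Laplacian} is the operator \eqref{eq:L} acting on functions on $M$. We set
\begin{equation*}
\fe=\fh\oplus\fd,\qquad\fs=\fe^\perp,\qquad k=\dim\fs=d-n,
\end{equation*}
and call $k$ the {\bf corank}. The {\bf Levi form} of $\mu\in\fs$ is
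\begin{equation*}
\omega_\mu(X,Y)=\langle\mu,[X,Y]\rangle,\qquad X,Y\in\fe.
\end{equation*}
\end{defi}

Since $[\fh,\fe]\subset\fe$, the kernel of $\omega_\mu$ contains $\fh$. Thus $\omega_\mu$ has the same rank on $\fe$ as on $\fd$.

\begin{defi}[Rank condition]\label{def:rank}
We say that $L$ satisfies the {\bf rank condition} if there is an orthogonal decomposition $\fg=\fg_1\oplus\cdots\oplus\fg_q$ into ideals such that $\fs$ is the sum of the spaces $\fs_p=\fs\cap\fg_p$ and, with $k_p=\dim\fs_p$,
\begin{equation*}
\rank\omega_\mu\geq2k_p\qquad\mbox{for all }\mu\in\fs_p\setminus\{0\},\quad1\leq p\leq q.
\end{equation*}
\end{defi}

The essential case is $q=1$; several ideals are allowed in order to cover groups which are not simple. The rank condition is assumed until the end of Section~\ref{s:main}.

\begin{rmqs}\label{rk:structure} $ $
\begin{enumerate}
\item After regrouping the ideals, we may suppose that $k_p\geq1$ for every $p$.
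\item We have $\fe=\bigoplus_p\fe_p$ with $\fe_p=\fe\cap\fg_p$, and the orthogonal projection $\pi:\fg\to\fe$ maps $\fg_p$ onto $\fe_p$. For $\mu\in\fs_p$ and $X,Y\in\fe$ one has $\langle\pi[X,\mu],Y\rangle=-\omega_\mu(X,Y)$. Hence the map $X\mapsto\pi[X,\mu]$ on $\fe$ has rank at least $2k_p$ if $\mu\neq0$. It vanishes on $\fh$ and on $\fe_{p'}$ for $p'\neq p$.
\item It follows that $\omega_\mu\neq0$ for every non-zero $\mu\in\fs$, that is, $\fe+[\fe,\fe]=\fg$. The structure has step two and $Q=n+2k=d+k$.
\item Multiplying $L$ by a constant, we arrange that $M$ has diameter $1$ for the Carnot--Carath\'eodory distance. The closed ball of radius $r$ about $o$ is denoted by $B_r$.
\end{enumerate}
\end{rmqs}

Let $\Delta_p=-\sum_aU_a^2$, where $(U_a)$ is an orthonormal basis of $\fg_p$. These Casimir operators are non-negative and bi-invariant. So $L^2(M)$ is the orthogonal sum of the joint eigenspaces of $L,\Delta_1,\ldots,\Delta_q$, which are finite-dimensional $G$-invariant spaces of smooth functions.

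Let $\Ee$ be a finite sum of joint eigenspaces, with orthonormal basis $(\varphi_j)$, and set $u_\Ee(g)=\sum_j\varphi_j(g)\overline{\varphi_j(e)}$. By $G$-invariance, the orthogonal projection onto $\Ee$ has integral kernel $u_\Ee(y^{-1}x)$. Therefore $u_\Ee$ is bi-$H$-invariant and
\begin{equation}\label{eq:proj}
u_\Ee^*=u_\Ee,\qquad u_\Ee(g)=\int_Gu_\Ee(yg)\overline{u_\Ee(y)}\d y,\qquad u_\Ee(e)=\|u_\Ee\|^2=\dim\Ee.
\end{equation}

\begin{defi}[Kernel]
The {\bf kernel} of the operator $\Phi(L,\Delta_1,\ldots,\Delta_q)$ is $K=\sum_\Ee\Phi(\Ee)u_\Ee$, where $\Ee$ runs over the joint eigenspaces and $\Phi(\Ee)$ is the value of $\Phi$ at the joint eigenvalue. It has {\bf frequency at most $\lambda$} if $\Phi(\Ee)=0$ whenever $L>\lambda^2$ on $\Ee$.
\end{defi}

The operator has integral kernel $K(y^{-1}x)$, so its norm on $L^1(M)$ is at most $\|K\|_{L^1}$. Moreover
\begin{equation}\label{eq:planch}
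\|K\|^2=\sum_\Ee|\Phi(\Ee)|^2\dim\Ee.
\end{equation}
Complete $X_1,\ldots,X_n$ by a basis $X_{n+1},\ldots,X_{n'}$ of $\fh$. For a word $I=(i_1,\ldots,i_N)$ in the letters $1,\ldots,n'$, put $|I|=N$ and $X^I=X_{i_1}\cdots X_{i_N}$, and define $\tilde X^I$ likewise.

\begin{lem}\label{lem:bernstein}
Let $\lambda\geq1$. If $K$ is a kernel of frequency at most $\lambda$, then
\begin{equation*}
\|X^I\tilde X^JK\|\lesssim\lambda^{|I|+|J|}\|K\|.
\end{equation*}
There is $C_0\geq1$ such that $\sqrt{\Delta_p}\leq C_0\lambda^2$ on every joint eigenspace on which $L\leq\lambda^2$.
\end{lem}

\begin{dem}
Let $E_\lambda\subset L^2(M)$ be the spectral subspace $\{L\leq\lambda^2\}$. On right-$H$-invariant functions, $L$ agrees with $-\sum_{i\leq n'}X_i^2$. Hence (A3) in Appendix~\ref{a:facts} gives
\begin{equation}\label{eq:bern}
\|X^Iu\|\lesssim\lambda^{|I|}\|u\|,\qquad u\in E_\lambda,
\end{equation}
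for even $|I|$. The odd case follows from $\|X_iv\|^2\leq\|X_i^2v\|\,\|v\|$. The space $E_\lambda$ is stable under right-invariant fields, and it contains both $K$ and $K^*$ by \eqref{eq:proj}. Thus
\begin{equation*}
\|X^I\tilde X^JK\|\lesssim\lambda^{|I|}\|\tilde X^JK\|=\lambda^{|I|}\|X^JK^*\|\lesssim\lambda^{|I|+|J|}\|K\|.
\end{equation*}
Since $\fg=\fe+[\fe,\fe]$, inequality \eqref{eq:bern} also gives $\|Uu\|\lesssim|U|\lambda^2\|u\|$ for $U\in\fg$ and $u\in E_\lambda$. This proves the last assertion.
\end{dem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Weights and Concentration of the Kernels \label{s:weights}}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The following functions measure how well the left- and right-invariant fields coming from $\fe$ span the directions of $\fg_p$.

\begin{defi}[Weights]
For $1\leq p\leq q$ and $g\in G$, let
\begin{equation*}
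w_p(g)=\min\left\{|\pi\Ad(g)\mu|\ :\ \mu\in\fs_p,\ |\mu|=1\right\}\in[0,1].
\end{equation*}
\end{defi}

As $\Ad(H)$ preserves $\fs_p$, the weight $w_p$ is a function on $M$. It is not smooth, but we shall never have to differentiate it.

\begin{lem}\label{lem:push}
For unit vectors $U_1,\ldots,U_N\in\fg_p$ and $u\in C^\infty(G)$, one has the pointwise bound
\begin{equation*}
w_p^N\,|U_1\cdots U_Nu|\leq C_N\sum_{|I|+|J|\leq N}|X^I\tilde X^Ju|.
\end{equation*}
\end{lem}

\begin{dem}
We use induction on $N$, the case $N=0$ being trivial. Fix $g$ with $w=w_p(g)>0$. The map $\pi\Ad(g):\fs_p\to\fe_p$ is bounded below by $w$. Its adjoint $(1-\pi)\Ad(g^{-1}):\fe_p\to\fs_p$ therefore has a right inverse of norm at most $1/w$. Choose $Y'\in\fe_p$ with $|Y'|\leq1/w$ and $(1-\pi)\Ad(g^{-1})Y'=(1-\pi)U_1$. Then
\begin{equation*}
U_1=Y+\Ad(g^{-1})Y',\qquad Y,Y'\in\fe,\qquad|Y|+|Y'|\leq3/w.
\end{equation*}
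We now regard $Y$ and $Y'$ as fixed elements of $\fg$. With $v=U_2\cdots U_Nu$, we have $U_1v(g)=Yv(g)+\tilde Y'v(g)$. Left- and right-invariant fields commute, so
\begin{equation*}
\tilde Y'v=U_2\cdots U_N\tilde Y'u,\qquad Yv=U_2\cdots U_NYu+\sum_{l=2}^NU_2\cdots[Y,U_l]\cdots U_Nu,
\end{equation*}
and $[Y,U_l]\in\fg_p$ because $\fg_p$ is an ideal. Consequently $w\,U_1v(g)$ is a linear combination, with bounded coefficients, of derivatives of order $N-1$ along $\fg_p$ of the functions $u$, $X_iu$ and $\tilde X_iu$, evaluated at $g$. The induction hypothesis applies to each of them.
\end{dem}

The rank condition makes the sets where the weights are small very thin.

\begin{lem}\label{lem:sublevel}
Let $P\subset\{1,\ldots,q\}$, $0<r\leq1$ and $\eps_p>0$ for $p\in P$. Then
\begin{equation*}
\big|\{x\in B_r\ :\ w_p(x)\leq\eps_pr\mbox{ for all }p\in P\}\big|\lesssim r^Q\prod_{p\in P}\eps_p^{k_p+1}.
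\end{equation*}
\end{lem}

\begin{dem}
Indices with $\eps_p>1$ can be removed from $P$, and for empty $P$ the bound is contained in (A1). The unit sphere of $\fs_p$ has an $\eps_p$-net with $O(\eps_p^{1-k_p})$ points. We shall obtain a factor $\eps_p^{2k_p}$ for each point of this net, which gives the exponent $k_p+1$.

\emph{Small radii.} By (A1), for small $r$ the ball $B_r$ is covered by the points $\exp(rX+r^2U)H$ with $X\in\fd$, $U\in\fs$ and $|X|,|U|\leq C$. In these variables the measure is comparable to $r^Q\d X\d U$. For $\mu\in\fs$ put
\begin{equation*}
f_{r,U}(X)\mu=r^{-1}\pi\Ad\big(\exp(rX+r^2U)\big)\mu.
\end{equation*}
This expression is linear in $\mu$. As $\pi\mu=0$, it extends smoothly to $r=0$, with $f_{0,U}(X)\mu=\pi[X,\mu]$. If $w_p\leq\eps_pr$ at the point considered, then $|f_{r,U}(X)\mu_p|\leq C'\eps_p$ for some $\mu_p$ in the net. It is thus enough to prove that
\begin{equation}\label{eq:local}
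\big|\{X\in\fd\ :\ |X|\leq C,\ |f_{r,U}(X)\mu_p|\leq C'\eps_p\mbox{ for }p\in P\}\big|\lesssim\prod_{p\in P}\eps_p^{2k_p},
\end{equation}
uniformly in $U$, in the unit vectors $\mu_p\in\fs_p$ and in small $r$.

Fix unit vectors $\mu_p^0\in\fs_p$. Choose a subspace $V_p$ of dimension $2k_p$ in $\pi[\fe,\mu_p^0]$, and let $\pi_p$ be the orthogonal projection onto it. By the second point of Remarks~\ref{rk:structure}, the linear map
\begin{equation*}
T:X\mapsto\big(\pi_p[X,\mu_p^0]\big)_{p\in P}
\end{equation*}
sends $\fe$ onto $\bigoplus_{p\in P}V_p$ and vanishes on $\fh$. So its restriction to $\fd$ is onto. Complete this restriction to a linear isomorphism $(T,T')$ defined on $\fd$. If $r$ is small and each $\mu_p$ is close to $\mu_p^0$, the map
\begin{equation*}
X\mapsto\Big(\big(\pi_pf_{r,U}(X)\mu_p\big)_{p\in P},\,T'X\Big)
\end{equation*}
is $C^1$-close to $(T,T')$ on the ball $|X|\leq C$. It is then uniformly bi-Lipschitz on that ball, which implies \eqref{eq:local}. By compactness of the unit spheres, \eqref{eq:local} holds for all $(\mu_p)$ and all $r\leq r_0$, for some $r_0>0$.

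\emph{Radii $r\geq r_0$.} It suffices to estimate the Haar measure of the set where $w_p\leq\eps_p$ for all $p\in P$. The group $\Ad(G)$ is the direct product of the adjoint groups of the ideals $\fg_p$, and $w_p$ depends only on the $p$th factor. Hence the $w_p$ are independent random variables, and we only need
\begin{equation}\label{eq:global}
\big|\{g\in G\ :\ |\pi\Ad(g)\mu|\leq\eps\}\big|\lesssim\eps^{2k_p},\qquad\mu\in\fs_p,\ |\mu|=1.
\end{equation}
Suppose that $\pi\Ad(g_0)\mu_0=0$. Then $\mu'=\Ad(g_0)\mu_0$ is a unit vector of $\fs_p$. The derivative of $g\mapsto\pi\Ad(g)\mu_0$ at $g_0$ along $\tilde X$ is $\pi[X,\mu']$, so the differential has rank at least $2k_p$. Thus $2k_p$ of the components of $\pi\Ad(g)\mu$ are part of a coordinate system near $g_0$, uniformly for $\mu$ near $\mu_0$. This gives \eqref{eq:global} locally. Finitely many such neighbourhoods cover the compact set of zeros $(g_0,\mu_0)$, and $|\pi\Ad(g)\mu|$ is bounded below outside their union.
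\end{dem}

We can now improve on the Cauchy--Schwarz inequality for kernels with large Casimir eigenvalues. In order to handle one derivative at the same time, we set
\begin{equation*}
\Zz_\lambda=\{\mathrm{Id},\lambda^{-1}\tilde X_1,\ldots,\lambda^{-1}\tilde X_n\}.
\end{equation*}
These operators act on functions on $M$ and do not enlarge supports.

\begin{theo}\label{theo:conc}
Let $\lambda\geq1$, $0<r\leq1$ and $\theta_1,\ldots,\theta_q\geq1$. Let $K$ be a kernel of frequency at most $\lambda$. Assume that, for each $p$ with $\theta_p>1$, it lies in the spectral subspace $\{\sqrt{\Delta_p}\geq\theta_p\lambda/(2r)\}$. Then, for $Z\in\Zz_\lambda$,
\begin{equation*}
\|ZK\|_{L^1(B_r)}^2\lesssim r^Q\prod_{p=1}^q\theta_p^{-k_p-1}\ \|K\|^2.
\end{equation*}
\end{theo}

\begin{dem}
Let $P=\{p:\theta_p>1\}$ and fix an integer $N$ with $4N>k+q$. For $p\in P$, write $K=\Delta_p^NK_p$, where $K_p$ is a kernel of frequency at most $\lambda$ and
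\begin{equation*}
\|K_p\|\lesssim\Big(\frac r{\theta_p\lambda}\Big)^{2N}\|K\|.
\end{equation*}
Then $ZK=\Delta_p^NZK_p$. Lemma~\ref{lem:push} at order $2N$, followed by Lemma~\ref{lem:bernstein}, gives
\begin{equation*}
\|w_p^{2N}ZK\|\lesssim\lambda^{2N}\|K_p\|\lesssim(r/\theta_p)^{2N}\|K\|.
\end{equation*}
Let $W$ be the maximum of $1$ and of the functions $\theta_pw_p/r$, $p\in P$. Since also $\|ZK\|\lesssim\|K\|$, we have shown that $\|W^{2N}ZK\|\lesssim\|K\|$.

By Lemma~\ref{lem:sublevel}, the set $B_r\cap\{W\leq2^j\}$ has measure $\lesssim2^{j(k+q)}r^Q\prod_p\theta_p^{-k_p-1}$ for $j\geq0$. Summing over $j$ gives
\begin{equation*}
\int_{B_r}W^{-4N}\lesssim r^Q\prod_{p=1}^q\theta_p^{-k_p-1},
\end{equation*}
and the theorem follows by the Cauchy--Schwarz inequality.
\end{dem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Counting Joint Eigenvalues \label{s:count}}
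%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In view of \eqref{eq:planch}, the $L^2$ norms of the kernels are governed by the following bounds.

\begin{theo}\label{theo:count}
Let $\lambda\geq1$, $\Lambda_1,\ldots,\Lambda_q\geq\lambda$ and $\Lambda=\max_p\Lambda_p$. Let $\Ee$ be a sum of joint eigenspaces on which $\sqrt L\leq\lambda$ and $\sqrt{\Delta_p}\leq\Lambda_p$ for all $p$. Then
\begin{equation}\label{eq:count1}
\dim\Ee\lesssim\lambda^n\prod_{p=1}^q\Lambda_p^{k_p}.
\end{equation}
If in addition $|\sqrt L-\tau|\leq\delta\lambda$ on $\Ee$, for some $\tau\in[\lambda/4,\lambda]$ and $\delta>0$, then
\begin{equation}\label{eq:count2}
\dim\Ee\lesssim\Big(\delta+\frac\Lambda{\lambda^2}\Big)\lambda^n\prod_{p=1}^q\Lambda_p^{k_p}.
\end{equation}
\end{theo}

\begin{rmq}\label{rk:weyl}
Taking $\Lambda_p=C_0\lambda^2$ in \eqref{eq:count1} and using Lemma~\ref{lem:bernstein}, we see that $L$ has $O(\lambda^Q)$ eigenvalues in $[0,\lambda^2]$, counted with multiplicity.
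\end{rmq}

\begin{dem}{\bf of Theorem~\ref{theo:count}}
Let $u=u_\Ee$ and $\nu=\dim\Ee=\|u\|^2$.

\emph{Step 1: the function $u$ is large on a box.} By \eqref{eq:proj}, we have $|u(\exp Y)-\nu|\leq\|Yu\|\,\|u\|$ for $Y\in\fg$. If $Y=X+\sum_pU_p$ with $X\in\fd$ and $U_p\in\fs_p$, then
\begin{equation*}
\|Yu\|\lesssim\Big(\lambda|X|+\sum_p\Lambda_p|U_p|\Big)\|u\|.
\end{equation*}
So for a small constant $c_0>0$ we have $|u|\geq\nu/2$ on
\begin{equation*}
\Omega=\Big\{\exp\Big(X+\sum_pU_p\Big)H\ :\ |X|\leq c_0/\lambda,\ |U_p|\leq c_0/\Lambda_p\Big\}.
\end{equation*}
The measure of $\Omega$ is comparable to $\lambda^{-n}\prod_p\Lambda_p^{-k_p}$, whence
\begin{equation}\label{eq:box}
\nu^2\lesssim\lambda^n\prod_p\Lambda_p^{k_p}\int_\Omega|u|^2.
\end{equation}
Bounding the integral by $\nu$ proves \eqref{eq:count1}. For \eqref{eq:count2}, it remains to show that
\begin{equation}\label{eq:goal}
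\lambda^3\int_\Omega|u|^2\lesssim E,\qquad\mbox{where }E:=(\delta\lambda^3+\lambda\Lambda)\|u\|^2\geq\lambda^2\|u\|^2.
\end{equation}

\emph{Step 2: a convex weight.} Let $\xi:M\to\fd$ be a smooth map such that $\xi(\exp(X+U)H)=X$ for small $X\in\fd$ and $U\in\fs$. Near $o$, its differential is invertible on the horizontal space. Fix $\chi\in C^\infty(M)$ with $0\leq\chi\leq1$, equal to $1$ near $o$, and supported where this invertibility holds. By compactness, the vectors $X_1\xi(g),\ldots,X_n\xi(g)$ are uniformly linearly independent for $gH\in{\rm supp}\,\chi$. Decreasing $c_0$, we have $\chi=1$ and $|\xi|\leq1/\lambda$ on $\Omega$.

Let $A\geq1$ be a constant to be chosen at the end. Until then, all constants are independent of $A$. We may assume $\lambda\geq A$, since \eqref{eq:goal} is trivial for bounded $\lambda$. Put
\begin{equation*}
a=A/\lambda\in[\lambda^{-1},1],\qquad\rho=(a^2+|\xi|^2)^{1/2},\qquad\psi=\chi\rho,\qquad\phi=\chi\rho^{-3}.
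\end{equation*}
As a function of $\xi\in\fd$, the weight $\rho$ has derivatives of order $j$ of size $O(\rho^{1-j})$, and its Hessian is at least $a^2\rho^{-3}$. Since $a\leq\rho\lesssim1$, the chain rule gives
\begin{equation}\label{eq:symb}
|X_i\psi|\lesssim1,\qquad|L\psi|\lesssim\lambda,\qquad|L^2\psi|\lesssim\phi+\lambda^2,\qquad a^2|L\phi|\lesssim\phi+\lambda^2.
\end{equation}
In the last two bounds, $\lambda^2$ accounts for the terms in which a derivative falls on $\chi$. We also have $X_iX_j\psi=\chi\,{\rm Hess}\,\rho\,(X_i\xi,X_j\xi)+O(1)$. Hence, for $\zeta\in\C^n$,
\begin{equation}\label{eq:hess}
{\rm Re}\sum_{i,j\leq n}(X_iX_j\psi)\zeta_i\overline{\zeta_j}\geq(ca^2\phi-C)|\zeta|^2.
\end{equation}

\emph{Step 3: the multiplier identity.} In this step, indices run from $1$ to $n$, integrals are over $G$, and $|\nabla u|^2=\sum_i|X_iu|^2$. The operator
\begin{equation*}
B=\sum_j(X_j\psi)X_j-\frac12(L\psi)
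\end{equation*}
is skew-symmetric. Therefore ${\rm Re}\langle(L-\tau^2)u,Bu\rangle={\rm Re}\sum_i\langle X_iu,[X_i,B]u\rangle$. Computing the commutator and integrating its term of order zero by parts, we find
\begin{eqnarray*}
{\rm Re}\langle(L-\tau^2)u,Bu\rangle&=&{\rm Re}\sum_{i,j}\int(X_iX_j\psi)\,X_iu\,\overline{X_ju}\ -\ \frac14\int(L^2\psi)|u|^2\\
&&+\ {\rm Re}\sum_{i,j}\int(X_j\psi)\,X_iu\,\overline{[X_i,X_j]u}.
\end{eqnarray*}
The assumptions on $\Ee$ and \eqref{eq:symb} give
\begin{equation*}
\|(L-\tau^2)u\|\leq2\delta\lambda^2\|u\|,\qquad\|\nabla u\|+\|Bu\|\lesssim\lambda\|u\|,\qquad\|[X_i,X_j]u\|\lesssim\Lambda\|u\|.
\end{equation*}
So the left-hand side of the identity and its last sum are $O(E)$. With $S=\int\phi|u|^2$, the bounds \eqref{eq:symb} and \eqref{eq:hess} now yield
\begin{equation}\label{eq:upper}
a^2\int\phi|\nabla u|^2\leq C(S+E).
\end{equation}
On the other hand, an integration by parts shows that
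\begin{equation*}
\int\phi|\nabla u|^2=\tau^2S+{\rm Re}\int\phi\,\overline u\,(L-\tau^2)u-\frac12\int(L\phi)|u|^2.
\end{equation*}
We multiply by $a^2$ and use $a^2\tau^2\geq A^2/16$, the bound $a^2\phi\leq a^{-1}\leq\lambda$, and \eqref{eq:symb}. This gives
\begin{equation}\label{eq:lower}
a^2\int\phi|\nabla u|^2\geq\frac{A^2}{16}S-C(S+E).
\end{equation}
For $A$ fixed large enough, \eqref{eq:upper} and \eqref{eq:lower} imply $S\lesssim E$. Since $\phi\geq\lambda^3/(A+1)^3$ on $\Omega$, we obtain \eqref{eq:goal}.
\end{dem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{$L^1$ Estimates \label{s:L1}}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The next result contains Theorem A, by Lemma~\ref{lem:examples}(a) in Appendix~\ref{a:rank}.

\begin{theo}\label{theo:L1}
Let $s>d/2$ and $0\leq\eps<s-d/2$. Let $F\in H^s(\R)$ be supported in $[1/3,3/4]$, let $\lambda\geq1$, and let $K$ be the kernel of $F(\sqrt L/\lambda)$. Then, for $Z\in\Zz_\lambda$,
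\begin{equation*}
\int_M\big(1+\lambda\,\dist(o,x)\big)^\eps\,|ZK(x)|\d x\lesssim\|F\|_{H^s}.
\end{equation*}
\end{theo}

\begin{dem}
Replace $F$ by its even extension. A smooth dyadic partition of unity on the Fourier side gives $F=\sum_{j\geq0}F_j$, where $F_j$ is even, $\widehat{F_j}$ is supported in $[-2^j,2^j]$, and
\begin{equation*}
\|F_j\|_{L^2}\lesssim2^{-js}\|F\|_{H^s}.
\end{equation*}
The series converges uniformly because $s>1/2$. Each $F_j$ is the convolution of $F$ with a Schwartz function at scale $2^{-j}$. Hence, for every $N$,
\begin{equation}\label{eq:tail}
|F_j(t)|\leq C_N2^{-jN}(1+t)^{-N}\|F\|_{L^2},\qquad t\in[0,\infty)\setminus[1/4,1].
\end{equation}
Fix $j$ and put
\begin{equation*}
R=2^j,\qquad r=\min(1,R/\lambda),\qquad\mbox{so that }1\leq\lambda r\leq R.
\end{equation*}
By (A2), the kernel $K_j$ of $F_j(\sqrt L/\lambda)$ is supported in $B_r$. We split $K_j=K'+K''$, where $K'$ is the part with $\sqrt L\in[\lambda/4,\lambda]$, and estimate both terms on $B_r$.

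\emph{The remainder.} We have $\|\tilde X_iK''\|=\|X_i(K'')^*\|\leq\|\sqrt L(K'')^*\|$. Thus \eqref{eq:planch}, \eqref{eq:tail} and Remark~\ref{rk:weyl} give $\|ZK''\|\lesssim R^{-N}\lambda^{Q/2}\|F\|_{L^2}$ for large $N$. As $|B_r|\lesssim r^Q$, it follows that
\begin{equation}\label{eq:rem}
\|ZK''\|_{L^1(B_r)}\lesssim R^{Q/2-N}\|F\|_{L^2}.
\end{equation}

\emph{The main term.} For $\theta=(\theta_1,\ldots,\theta_q)\in\{1,2,4,\ldots\}^q$, set $\Lambda_p=\theta_p\lambda/r\geq\lambda$. Let $K_\theta$ be the part of $K'$ on which, for every $p$,
\begin{equation*}
\sqrt{\Delta_p}\leq\Lambda_p\quad\mbox{if }\theta_p=1,\qquad\Lambda_p/2<\sqrt{\Delta_p}\leq\Lambda_p\quad\mbox{if }\theta_p>1.
\end{equation*}
Then $K'=\sum_\theta K_\theta$. By Lemma~\ref{lem:bernstein}, $K_\theta$ vanishes unless $\theta_p\leq2C_0\lambda r\leq2C_0R$ for all $p$. So the sum has $O((1+j)^q)$ non-zero terms.

Divide $[1/4,1]$ into $R$ intervals $J$ of equal length. Since $\|F_j'\|_{L^2}\leq R\|F_j\|_{L^2}$,
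\begin{equation*}
\sum_J\sup_J|F_j|^2\lesssim R\|F_j\|_{L^2}^2+R^{-1}\|F_j'\|_{L^2}^2\lesssim R\|F_j\|_{L^2}^2.
\end{equation*}
We apply \eqref{eq:count2} to each window $\sqrt L\in\lambda J$, with $\delta=1/R$. Here
\begin{equation*}
\delta+\frac\Lambda{\lambda^2}=\frac1R+\frac{\max_p\theta_p}{\lambda r}\leq\frac2{\lambda r}\prod_p\theta_p.
\end{equation*}
Together with \eqref{eq:planch}, this gives
\begin{equation*}
\|K_\theta\|^2\lesssim\frac R{\lambda r}\,\lambda^n\Big(\frac\lambda r\Big)^k\prod_p\theta_p^{k_p+1}\ \|F_j\|_{L^2}^2.
\end{equation*}
The powers of $\theta_p$ cancel against those of Theorem~\ref{theo:conc}. Since $Q-k=n+k=d$, we get
\begin{equation*}
\|ZK_\theta\|_{L^1(B_r)}^2\lesssim R\,(\lambda r)^{d-1}\|F_j\|_{L^2}^2\leq R^d\|F_j\|_{L^2}^2.
\end{equation*}

Summing over $\theta$ and adding \eqref{eq:rem}, with $N$ large, we arrive at
\begin{equation*}
\|ZK_j\|_{L^1(M)}\lesssim(1+j)^q\,2^{j(d/2-s)}\|F\|_{H^s}.
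\end{equation*}
On the support of $K_j$, the weight in the statement is $O(2^{j\eps})$. The sum over $j$ converges because $\eps<s-d/2$.
\end{dem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Application to Spectral Multipliers \label{s:main}}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{theo}\label{theo:main}
Let $G$ be a compact connected Lie group and $M=G/H$ a homogeneous space of dimension $d$. Let $L$ be an invariant sub-Laplacian on $M$ which satisfies the rank condition.
\begin{enumerate}[(i)]
\item For $s>d/2$ and $1<p<\infty$,
\begin{equation*}
\|F(\sqrt L)\|_{L^1\to L^{1,\infty}}\leq C_s\|F\|_{(s)},\qquad\|F(\sqrt L)\|_{L^p\to L^p}\leq C_{s,p}\|F\|_{(s)}.
\end{equation*}
\item The Bochner--Riesz means $(1-L/\lambda^2)_+^\alpha$ of order $\alpha>(d-1)/2$ are bounded on $L^p(M)$ for $1\leq p\leq\infty$, uniformly in $\lambda\geq1$.
\item Assertion (i) is false for every $s<d/2$.
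\end{enumerate}
\end{theo}

\begin{rmqs} $ $
\begin{enumerate}
\item Theorem B and the other cases listed in the introduction follow from Lemma~\ref{lem:examples}.
\item Under the rank condition, the critical order is the same for all invariant metrics on the distribution. No information on their geodesic flows is needed.
\item Assertion (iii) is the lower bound of {\rm\cite{MMN}}. It is included to show that (i) is sharp.
\end{enumerate}
\end{rmqs}

\begin{dem}
(i) Different cutoffs in \eqref{eq:MH} give equivalent norms. We take $\eta$ supported in $(1/3,3/4)$ with $\sum_{j\in\mathbb Z}\eta(2^{-j}t)=1$ for $t>0$, and normalize $\|F\|_{(s)}=1$. By Sobolev embedding, $\sup|F|\lesssim1$. Let
\begin{equation*}
T_j=\eta(2^{-j}\sqrt L)F(\sqrt L),
\end{equation*}
and let $K_j$ now denote the kernel of $T_j$. The operator $F(\sqrt L)-\sum_{j\geq0}T_j$ involves only the finitely many eigenvalues of $L$ in $[0,1]$. It is therefore bounded on $L^1$, uniformly in $F$.

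For $j\geq0$, we apply Theorem~\ref{theo:L1} to $\eta F(2^j\cdot)$, with $\lambda=2^j$ and some $\eps>0$. Let $y,y'\in G$ project to points of $M$ at distance $t>0$. The case $Z={\rm Id}$ gives
\begin{equation*}
\int_{\dist(xH,yH)\geq2t}\big(|K_j(y^{-1}x)|+|K_j(y'^{-1}x)|\big)\d x\lesssim(2^jt)^{-\eps}.
\end{equation*}
A horizontal curve from $yH$ to $y'H$ lifts to a curve $\gamma$ in $G$ with $\gamma^{-1}\dot\gamma=\sum_{i\leq n}c_iX_i$, where $(\sum_ic_i^2)^{1/2}$ is its speed. The derivative of $K_j(\gamma^{-1}x)$ along the curve is $-\sum_ic_i(\tilde X_iK_j)(\gamma^{-1}x)$. As $K_j$ is bi-$H$-invariant, the cases $Z=\lambda^{-1}\tilde X_i$ give
\begin{equation*}
\int_G|K_j(y^{-1}x)-K_j(y'^{-1}x)|\d x\lesssim2^jt.
\end{equation*}
Now $\sum_j\min(2^jt,(2^jt)^{-\eps})\lesssim1$. Hence the partial sums of $\sum_{j\geq0}T_j$ satisfy the hypotheses of (A4) uniformly, and they are uniformly of weak type $(1,1)$. They converge strongly on $L^2$, so the limit is also of weak type $(1,1)$. The $L^p$ bounds follow by Marcinkiewicz interpolation and duality.

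(ii) For $t\geq0$, write $(1-t^2)_+^\alpha=\beta(t)+F(3t/4)$, where $\beta\in C_c^\infty(\R)$ is even and $F$ is supported in $[1/3,3/4]$. Then $F\in H^s$ for all $s<\alpha+1/2$, and $\alpha+1/2>d/2$. So Theorem~\ref{theo:L1}, at frequency $4\lambda/3$, bounds the second term on $L^1$. The dyadic pieces of $\beta$ are $O(2^{-jN}(1+t)^{-N})$ on the whole half-line. The argument leading to \eqref{eq:rem} therefore bounds $\beta(\sqrt L/\lambda)$ on $L^1$. Duality and interpolation give the other exponents.

(iii) The norm \eqref{eq:MH} is dominated by its $L^\infty$ Sobolev analogue of any larger order. If (i) held for some $s<d/2$, we would contradict (A5) by taking $p$ close to $1$.
\end{dem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Standard Facts on Sub-Laplacians \label{a:facts}}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The following published results are stated for our step-two structures.

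\begin{enumerate}
\item[(A1)] \emph{Balls} \cite{NSW}. The measure of $B_r$ is comparable to $r^Q$ for $0<r\leq1$. In particular, $M$ is a doubling metric measure space. For small $r$,
\begin{equation*}
B_r\subset\{\exp(X+U)H\ :\ X\in\fd,\ U\in\fs,\ |X|\leq Cr,\ |U|\leq Cr^2\}.
\end{equation*}
The inclusion can be checked directly: in the chart $(X,U)$, a horizontal curve of unit speed satisfies $|\dot X|\lesssim1$ and $|\dot U|\lesssim|X|+|U|$.

\item[(A2)] \emph{Finite speed of propagation} \cite{Me}. The kernel of $\cos(t\sqrt L)$ is supported in $B_{|t|}$. By Fourier inversion, if $F$ is even and $\widehat F$ is supported in $[-R,R]$, then the kernel of $F(\sqrt L/\lambda)$ is supported in $B_{R/\lambda}$.

\item[(A3)] \emph{Maximal subelliptic estimates} \cite{RS}. Let $L'=-\sum_{i\leq n'}X_i^2$, where the fields are bracket-generating on the compact manifold $G$. Then $L'$ is hypoelliptic, has compact resolvent, and
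\begin{equation*}
\sum_{|I|\leq2N}\|X^Iu\|\leq C_N\|(1+L')^Nu\|,\qquad u\in C^\infty(G).
\end{equation*}

\item[(A4)] \emph{Singular integrals} \cite{CW}. On a doubling metric measure space, let $T$ be an operator with integral kernel $T(x,y)$ such that $\|T\|_{L^2\to L^2}\leq1$ and
\begin{equation*}
\sup_{y\neq y'}\int_{\dist(x,y)\geq2\dist(y,y')}|T(x,y)-T(x,y')|\d x\leq1.
\end{equation*}
Then $T$ is of weak type $(1,1)$, with a constant depending only on the space.

\item[(A5)] \emph{Lower bound} \cite[Theorem 1.1]{MMN}. Let $L$ be a bracket-generating sub-Laplacian on a manifold of dimension $d$, and let $1\leq p\leq\infty$. Suppose that the $L^p$ norms of its spectral multipliers are bounded by a constant times the analogue of \eqref{eq:MH} built on the $L^\infty$ Sobolev space of order $s$. Then $s\geq d\,|1/2-1/p|$.
\end{enumerate}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
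\section{The Rank Condition in Examples \label{a:rank}}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{lem}\label{lem:examples}
Let $\ell$ be the rank of $G$. The rank condition holds, for every invariant metric, in each of the following cases.
\begin{enumerate}[(a)]
\item The group $G$ is semisimple and $\fs$ is a sum of abelian subspaces of its simple ideals. This includes $H=\{e\}$, $\fd=\ft^\perp$.
\item The corank is one and the distribution is bracket-generating.
\item The group $G$ is simple and $2k\leq\ell$.
\item The group $G$ is semisimple, $H=\{e\}$, $5k\leq d-\ell$, and $\fd$ belongs to an open dense subset of the Grassmannian of subspaces of codimension $k$.
\item The space $M$ is $SO(m)/SO(m-j)$ with $j\geq2$ and $2m\geq j(j+1)$, or $U(m)/U(m-j)$ with $j\geq1$ and $m\geq j(j+1)$, and $\fd$ consists of the off-diagonal blocks.
\end{enumerate}
\end{lem}

\begin{dem}
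(a) Let $\fg_p$ be a simple ideal, of rank $\ell_p$, and $\ft_p$ a maximal abelian subspace of $\fg_p$ containing $\fs_p$. For $\mu\in\ft_p\setminus\{0\}$, consider the form $\langle\mu,[\cdot,\cdot]\rangle$ on $\ft_p^\perp\cap\fg_p\subset\fe$. Its rank is the number of roots $\alpha$ with $\alpha(\mu)\neq0$. Let $V\neq\{0\}$ be the span of these roots.

Let $\beta$ be a root with $\beta(\mu)=0$ which is not orthogonal to one such $\alpha$. Reflecting $\alpha$ in $\beta^\perp$ gives a root $\alpha-c\beta$, with $c\neq0$, which does not vanish at $\mu$. So $\beta\in V$. Every root thus lies in $V$ or in $V^\perp$, and irreducibility forces $\dim V=\ell_p$. Roots come in opposite pairs, so the rank is at least $2\ell_p\geq2k_p$.

In the remaining cases we take $q=1$.

(b) If $\omega_\mu$ vanished, $\fe$ would be a proper subalgebra. So $\omega_\mu$ is a non-zero alternating form, and its rank is at least $2$.

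(c) Every $\mu\neq0$ lies in a maximal abelian subspace. By the proof of (a), the form $\langle\mu,[\cdot,\cdot]\rangle$ has rank at least $2\ell$ on $\fg$. Restriction to a subspace of codimension $k$ lowers the rank by at most $2k$. Hence $\rank\omega_\mu\geq2\ell-2k\geq2k$.

(d) The rank of $\langle\mu,[\cdot,\cdot]\rangle$ on $\fg$ is the dimension of the adjoint orbit of $\mu$. The union of the orbits of dimension at most $d-\ell-k$ is a closed semi-algebraic cone. Its dimension is at most $d-k$, because the orbit space has dimension $\ell$. An open dense set of $k$-dimensional subspaces $\fs$ therefore meet this cone only at $0$. For such $\fs$ and $\mu\in\fs\setminus\{0\}$, we get $\rank\omega_\mu>d-\ell-3k\geq2k$.

(e) Identify $\fd$ with the space of $j\times(m-j)$ matrices. Then $\fs$ is $\mathfrak{so}(j)$ or $\mathfrak u(j)$, and $\mu\in\fs$ acts on $\fd$ by left multiplication. A non-zero $\mu$ has real rank at least $2$, so $\rank\omega_\mu\geq2(m-j)$. The corank is $j(j-1)/2$ in the real case and $j^2$ in the complex case. In both, the assumption on $m$ says that $m-j\geq k$.
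\end{dem}

\end{document}
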